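\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\fh}{\mathfrak h}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sinc}{sinc}

\begin{document}
\title{A Cauchy fixed point for stochastic vertex models on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study stochastic vertex models with real arrow counts, or equivalently the alternating heat-bath dynamics of a one-dimensional interface. Suppose the increment density is even, positive and continuous, with tail $c/y^2+O(y^{-4})$. We prove that, from general initial data and under $1:1:2$ scaling, the height converges to a single scale invariant Markov process, which we call the Cauchy fixed point. It preserves the Cauchy process and differs from the Edwards--Wilkinson, KPZ and Brownian castle fixed points. For stationary and flat initial data, its one-point characteristic functions are Fredholm determinants of deformed sine kernels. The key tool is a Markov duality between the model with Cauchy increments and a continuum limit of the $q$-Hahn process at $q=0$.
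\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A universality class of random interfaces may be regarded as understood once three things are in hand:
\begin{enumerate}
\item A scale invariant Markov process which serves as its fixed point.
\item Exact formulas for distributions of this process.
\item A proof that models with no algebraic structure converge to it.
\end{enumerate}
For the Edwards--Wilkinson class, where height, space and time scale as $1:2:4$, the formulas are Gaussian. For the Kardar--Parisi--Zhang (KPZ) class, with scaling $1:2:3$, they come from integrable models \cite{MQR}. Many of those models are degenerations of the stochastic higher spin vertex models of Corwin and Petrov \cite{CP}, who asked whether their family gives access to phenomena outside the KPZ class.

In this paper we obtain from that family a further class, with scaling $1:1:2$, and we establish all three items for it. In our models each new height is sampled given its two neighbors, with density proportional to $p(h-h_{\rm left})\,p(h_{\rm right}-h)$. We show that for every regular even $p$ with an inverse square tail, and for general initial data, the rescaled height converges to the same process $\fh(t,x)$ (Theorem \ref{t.main}). If $\fh(0,\cdot)$ is a two-sided Cauchy process, then
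\begin{equation}\label{e.intro}
\EE\, e^{ik\fh(t,0)}=\det(I-K)_{L^2(0,|k|)},\qquad K(u,v)=\frac1{2\pi}\int_\R\big(1-e^{-2t/\xi^2}\big)e^{i(u-v)\xi}\,d\xi .
\end{equation}
If $\fh(0,\cdot)=0$, the same holds with $4t$ in place of $2t$ and with $K$ restricted to functions that are odd about the midpoint of the interval (Theorem \ref{t.limit}). These two laws are the counterparts of the stationary and flat laws of KPZ theory. Here it is the characteristic function, rather than the distribution function, which is a Fredholm determinant.

The link to \cite{CP} is a duality. When $p$ is the Cauchy density, the Fourier variables of the height evolve as masses which merge and split. Up to a conjugation, positive masses follow a continuum limit of the $q$-Hahn process \cite{Pov}, \cite[Section 5.6]{CP} at $q=0$. Thus our solvable model is dual to a limit of the four-parameter family, rather than a member of it.

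The closest earlier work is that of Cannizzaro and Hairer \cite{CH}. They discovered the Brownian castle, a $1:1:2$ fixed point built from the Brownian web. Its stationary law is singular with respect to the Cauchy process, and its flat one-point law is Gaussian, so it differs from $\fh$ in both respects. They also suggested building castles on the Brownian net \cite{SS}, and our limiting dual is of that general type. Heat-bath dynamics with log-concave $p$ were studied in \cite{CLL,LLTZ}, and the stationary fluctuations found in \cite{LLTZ} are Gaussian. Invariant laws for automata with real alphabets are treated in \cite{Cas}. The determinantal structure of the $q=0$ process was found in \cite{DPPP}, following Sch\"utz \cite{Sch}, and a crossover from KPZ to diffusive behavior for it appears in \cite{DP}. For determinants of the type \eqref{e.intro} and their integro-differential Painlev\'e equations, see \cite{CT}. Our universality proof is a Lindeberg comparison with the solvable model, combined with an entropy argument in the spirit of \cite{GPV}.

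All convergence below is in finite-dimensional distributions. Joint laws of $\fh$ are given in general by a convergent series. We obtain multi-point determinants only for stationary data, at one time, and for Fourier variables of one sign.

\subsection{Outline}
Section \ref{s.model} defines the models and proves the duality. Section \ref{s.fred} solves the Cauchy model at finite time. Section \ref{s.fp} constructs the fixed point and contains the main theorems. Section \ref{s.univ} compares a general model with the Cauchy model, using estimates proved in Appendices \ref{a.step} and \ref{a.eq}.

\section{Real spin stochastic vertex models}\label{s.model}

\subsection{Definitions and construction of processes}
We write $\br y=1+|y|$ and $\sinc y=\sin(y)/y$. The letter $c$ denotes constants which may change from line to line.

\begin{definition}[Vertex weights]
A probability density $p$ on $\R$ is \emph{admissible} if it is even, continuous and strictly positive, and
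\[
p(y)=\frac1{\pi y^2}+O(y^{-4}),\qquad |y|\to\infty .
\]
Other tail constants are reduced to this one by rescaling heights. The \emph{Cauchy model} is the case $p^\circ(y)=1/(\pi(1+y^2))$. A vertex whose two real inputs have sum $d$ produces outputs $(y,d-y)$, where $y$ has density
\[
L(y|d)=\frac{p(y)p(d-y)}{(p*p)(d)} .
\]
\end{definition}

Note that $p(y)$ and $(p*p)(y)$ are both comparable to $\br y^{-2}$.

\begin{definition}[Height function]
The height $h(t,x)$ is defined for integers $t\ge0$ and $x\equiv t \pmod 2$. Given $h(t,\cdot)$, put $d(t,x)=h(t,x+1)-h(t,x-1)$. Independently for each $x$, set
\[
h(t+1,x)=h(t,x-1)+y,\qquad y\sim L(\cdot\,|d(t,x)).
\]
\emph{Flat} initial data is $h(0,\cdot)=0$. \emph{Stationary} initial data has $h(0,0)=0$ and independent increments with density $p*p$.
\end{definition}

Splitting a $p*p$ variable according to $L$ gives two independent $p$ variables. Hence stationary increments remain independent with density $p*p$ at all times. Sites are always assumed to have the parity appropriate to their time.

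\subsection{Duality}

\begin{definition}[Dual process]
A \emph{configuration} is a finite signed sum $\ka=\sum_jk_j\delta_{x_j}$ with distinct $x_j$. Put $\|\ka\|=\sum_j|k_j|$, $\br{\ka,g}=\sum_jk_jg(x_j)$ and $f_g(\ka)=e^{i\br{\ka,g}}$. The kernel $D$ independently replaces each atom $k\delta_x$ by
\begin{itemize}
\item $k\delta_{x-1}$ or $k\delta_{x+1}$, each with weight $\frac12e^{-|k|}$;
\item $uk\delta_{x-1}+(1-u)k\delta_{x+1}$, with weight $|k|e^{-|k|}\,du$ for $u\in(0,1)$.
\end{itemize}
Masses arriving at the same site are added. This kernel is sub-Markov and does not increase $\|\ka\|$.
\end{definition}

Let $\psi_d(k)=\int e^{ik(y-d/2)}L(y|d)\,dy$, and write $\psi^\circ_d$ in the Cauchy case.

\begin{proposition}\label{p.dual}
In the Cauchy model, $\EE\big[e^{i\br{\ka,h(t+1,\cdot)}}\,\big|\,h(t,\cdot)\big]=(Df_{h(t,\cdot)})(\ka)$, and
\begin{equation}\label{e.psi}
\psi^\circ_d(k)=e^{-|k|}\big(\cos(kd/2)+|k|\sinc(kd/2)\big).
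\end{equation}
\end{proposition}

\begin{proof}
For $k\ge0$, Fourier inversion gives
\[
\int e^{iky}p^\circ(y)p^\circ(d-y)\,dy=\frac1{2\pi}\int e^{-|k-j|-|j|+ijd}\,dj
=\frac{e^{-k}}{2\pi}\Big(\int_0^ke^{ijd}dj+\frac1{2+id}+\frac{e^{ikd}}{2-id}\Big).
\]
Dividing by $(p^\circ*p^\circ)(d)=\frac1{2\pi}\frac4{4+d^2}$ yields $e^{-k}\big(\frac12+\frac12e^{ikd}+\int_0^ke^{ijd}dj\big)$. This proves both claims for one atom of positive mass. Negative masses follow by complex conjugation, and several atoms by conditional independence.
\end{proof}

\section{Fredholm determinant formulas}\label{s.fred}

\begin{definition}
A \emph{symbol} is a bounded function $\sigma$ on $\R$ such that $1-\sigma(\xi)-a/(\xi-i)$ is integrable for some constant $a$. Put
\[
K_\sigma(w)=\lim_{R\to\infty}\frac1{2\pi}\int_{-R}^R(1-\sigma(\xi))e^{iw\xi}\,d\xi .
\]
This function is bounded and continuous away from $0$, and $K_\sigma(0)$ is the average of its one-sided limits. For a bounded kernel on an interval $J$, we interpret $\det(I-K)$ as the series $\sum_r\frac{(-1)^r}{r!}\int_{J^r}\det[K(u_a,u_b)]\,du$.

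Given $k_1,\dots,k_l\ge0$, cut $[0,\sum k_j]$ into consecutive intervals $I_1,\dots,I_l$ of these lengths. Let $\Det(\sigma_1,\dots,\sigma_l;\vec k)$ be $\det(I-K)$ for the kernel $K(u,v)=K_{\sigma_j}(u-v)$, $u\in I_j$. For even $\sigma$, let $\Det^{\rm odd}(\sigma;k)$ be $\det(I-K)$ on $[0,k/2]$ for the kernel $K_\sigma(u-v)-K_\sigma(u+v)$.
\end{definition}

\begin{theorem}\label{t.fred}
Consider the Cauchy model, and let
\[
\sigma_{t,x}(\xi)=(1-2i/\xi)^{-(t+x)/2}(1+2i/\xi)^{-(t-x)/2}.
\]
For stationary initial data, $x_1>\dots>x_l$ and $k_j\ge0$,
\[
\EE\, e^{i\sum_jk_jh(t,x_j)}=\Det(\sigma_{t,x_1},\dots,\sigma_{t,x_l};\vec k).
\]
For flat initial data, $\EE\,e^{ikh(t,x)}=\Det^{\rm odd}\big((1+4/\xi^2)^{-t};|k|\big)$.
\end{theorem}

We solve a version of the dual with masses in $\eta\Z_{\ge0}$ and then let $\eta\to0$. Put
\[
\rho=\frac{1-\eta}{1+\eta},\qquad \gamma=\frac1{1+\eta},\qquad \sigma_\pm(z)=\gamma\,\frac{1-z^{\mp1}}{1-\rho z^{\mp1}} .
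\]
For $N\ge1$, let $b_0=b_N=\gamma^N/(1+\rho)$, and let $b_s=\eta\gamma^N$ for $0<s<N$.

\begin{rem}
In the notation of \cite{CP}, $b_s=\gamma^N\rho^{-s}\varphi_{0,\rho,\rho^2}(s|N)$. Since total mass is conserved, the $b_s$ are the $q$-Hahn weights at $q=0$ up to a constant and a conjugation.
\end{rem}

\begin{lemma}\label{l.wedge}
In the exterior algebra over $\mathbb C$ of the space of rational functions of $z$,
\[
\bigwedge_{u=1}^Nz^u\sigma_+\sigma_-=\sum_{s=0}^Nb_s\Big(\bigwedge_{u\le s}z^u\sigma_+\Big)\wedge\Big(\bigwedge_{u>s}z^u\sigma_-\Big).
\]
\end{lemma}

\begin{proof}
Multiply every factor by $(1-\rho z)(1-\rho/z)/(\gamma(1-1/z))$. This turns $\sigma_+$, $\sigma_-$ and $\sigma_+\sigma_-$ into $1-\rho z$, $\rho-z$ and $\gamma(1-z)$. Both sides now lie in the $N$th exterior power of the span of $z,\dots,z^{N+1}$. Comparing coefficients of the basis element which omits $z^{j+1}$, we need $\gamma^N=\sum_sb_s\rho^{|j-s|}$ for $0\le j\le N$. This is a geometric sum, since $\eta=(1-\rho)/(1+\rho)$.
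\end{proof}

\begin{proof}[Proof of Theorem \ref{t.fred}]
For $\ka=\eta\sum_{u=1}^N\delta_{x_u}$ with $x_1\ge\dots\ge x_N$, set
\[
r_u=z^u\sigma_+^{(t+x_u)/2}\sigma_-^{(t-x_u)/2}.
\]
For $t\ge0$ these functions have no poles on $|z|=1$, and we identify them with their Laurent series there. Let $\Lambda$ be any alternating $N$-linear functional on such series, and put $\Phi^\eta_t(\ka)=\Lambda(r_1,\dots,r_N)$.

Apply Lemma \ref{l.wedge}, multiplied by a common rational factor, to the rows belonging to each site. This gives $\Phi^\eta_{t+1}=D^\eta\Phi^\eta_t$, where $D^\eta$ moves $s$ of the particles at a site to the right and the others to the left, with weight $b_s$. As $\eta\to0$, the sums defining $D^\eta$ are Riemann sums for the integrals defining $D$. Suppose that $\Phi^\eta_0$ converges to the characteristic function of the initial data, uniformly over bounded masses on any finite set of sites. By induction and Proposition \ref{p.dual}, $\Phi^\eta_t$ then converges to the characteristic function of $h(t,\cdot)$.

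At time $0$ we have $r_u=z^u\beta^{x_u/2}$, where $\beta=\sigma_+/\sigma_-=(\rho-z^{-1})/(1-\rho z^{-1})$. This is a power series in $z^{-1}$ with constant term $\rho$. It satisfies $\beta(1/z)=1/\beta(z)$ and $\beta(-1)=1$.

\emph{Stationary data.} Let $\Lambda$ be the determinant of the coefficients of $z^1,\dots,z^N$. At time $0$, the rows with $x_u\ge0$ come first and are lower triangular, and the other rows are upper triangular. So $\Phi^\eta_0=\prod_u\rho^{|x_u|/2}$, which converges to $\exp(-\sum_jk_j|x_j|)$ as required.

It remains to take the limit of the determinant at time $t$. With $z=e^{i\theta}$ and $\xi=\frac2\eta\tan\frac\theta2$, we have $\sigma_\pm=(1\mp2i/\xi)^{-1}$. Hence the $(u,v)$ entry is $\delta_{uv}-\eta K^\eta(u,v)$, where
\[
K^\eta(u,v)=\frac1{2\pi}\int_\R(1-\sigma_{t,x_u}(\xi))\,e^{2i(u-v)\arctan(\eta\xi/2)}\frac{d\xi}{1+\eta^2\xi^2/4}.
\]
Write $1-\sigma_{t,x}$ as $x(1-\sigma_+)$ plus an integrable function, and apply dominated convergence to the latter. The term $1-\sigma_+$ contributes $\gamma$ on the diagonal, $2\gamma^2\rho^{u-v-1}$ below it, and $0$ above it. Thus $K^\eta$ is bounded and converges to the stated kernel, also on the diagonal. By Hadamard's inequality the determinant converges to the Fredholm series.

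\emph{Flat data.} Take $N$ even. Define an antisymmetric form by $\omega(z^a,z^b)=(-1)^{a+b}\sgn(b-a)$, and let
\[
\Lambda=\Pf[\omega(r_u,r_v)]\big/\Pf[\omega(z^u,z^v)].
\]
Shift invariance gives $\omega(FG,H)=\omega(G,F(1/z)H)$. At time $0$, for $u<v$, the series $z^u\beta^{(x_u-x_v)/2}$ contains only powers less than $v$. Therefore
\[
\omega(r_u,r_v)=\omega(z^u\beta^{(x_u-x_v)/2},z^v)=(-1)^{u+v}\beta(-1)^{(x_u-x_v)/2}=\omega(z^u,z^v),
\]
and $\Phi^\eta_0=1$ as required.

At time $t$, with all mass at one site, $\omega(r_u,r_v)=\omega(\sigma z^u,z^v)$, where $\sigma=(\sigma_+\sigma_-)^t=(1+4/\xi^2)^{-t}$. We use Gordon's reduction of such a Pfaffian to a determinant (cf.\ \cite{Ste}). The reflection $z^u\mapsto z^{N+1-u}$ changes the sign of this form, so its even and odd subspaces are isotropic. They have bases $(1+z)P_a$ and $O_a=(1-z)P_a$, where $P_a$ runs over a basis of the palindromic combinations of $z,\dots,z^{N-1}$. With $(\cdot,\cdot)$ the standard pairing of coefficients, the definition of $\omega$ gives $\omega(G,(1+z)P)=-(G,(1-z)P)$. Hence
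\[
\Phi^\eta_t=\frac{\det[(\sigma O_a,O_b)]}{\det[(O_a,O_b)]}=\det\big[\hat\sigma_{a-b}-\hat\sigma_{a+b-1}\big]_{a,b=1}^{N/2},
\]
where $\hat\sigma_a$ are the Laurent coefficients of $\sigma$. The limit is taken as before. Negative $k$ follows from the symmetry $h\mapsto-h$.
\end{proof}

\section{The Cauchy fixed point}\label{s.fp}

\subsection{Scaling limit of the dual process}
From now on $h_n$ denotes the rescaled profile $\e x\mapsto\e h(n,x)$. The kernel $D$ is rescaled accordingly: atoms sit on $\e\Z$, and $|k|$ is replaced by $\e|k|$ in the weights. We fix $\bar k$ and $T$, consider configurations with $\|\ka\|\le\bar k$ and at most $T\e^{-2}$ steps, and let constants depend on $\bar k,T$. Operator norms refer to bounded functions with the supremum norm.

Let $C$ be one step of coalescing simple random walks which carry the masses. Let $S_j$ be the same step, except that atom $j$ is split uniformly between its two neighboring sites. With $\theta_j=\e|k_j|$, write
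\[
D=C+A+R,\qquad A=\sum_j\big(\theta_j(S_j-C)-\tfrac12\theta_j^2\,C\big).
\]

\begin{lemma}\label{l.bounds}
We have $\|AC^n\|\le c\e(n+1)^{-1/2}$ and $\|RC^n\|\le c\e^2(n+1)^{-1/2}$.
\end{lemma}

\begin{proof}
Let $\mathsf c$ and $\mathsf s$ denote a jump and a split of one atom. The step of $D$ for that atom is
\[
\mathsf c+\theta e^{-\theta}(\mathsf s-\mathsf c)-(1-(1+\theta)e^{-\theta})\,\mathsf c .
\]
Expand the product over atoms. A term containing a factor $\mathsf s-\mathsf c$ compares configurations which differ only in how mass is shared between two adjacent sites. Under a common system of coalescing walks, they agree once the walks from those two sites meet. So such a term, followed by $C^n$, has norm at most $c(n+1)^{-1/2}$ times its coefficient.

Since $\sum\theta_j\le\e\bar k$, these coefficients total $O(\e)$ in $A$ and $O(\e^2)$ in $R$. The remaining coefficients total $O(\e^2)$ in $A$ and $O(\e^3)$ in $R$. Finally, $\e\le c(n+1)^{-1/2}$.
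\end{proof}

Now expand
\begin{equation}\label{e.dyson}
D^N=\sum_{r\ge0}\ \sum_{n_0+\dots+n_r=N-r}C^{n_0}(A+R)C^{n_1}\cdots(A+R)C^{n_r}.
\end{equation}
By Lemma \ref{l.bounds} and the Dirichlet integral, the $r$th term has norm at most $(c\e\sqrt N)^r/\Gamma(1+r/2)$. The terms containing $R$ have total norm $O(\e)$. In particular,
\begin{equation}\label{e.short}
\|D^N-C^N\|\le c\e\sqrt N .
\end{equation}

\begin{definition}[The limiting kernels]
Let $(\mathcal C_sf)(\ka)$ be the expectation of $f$ at time $s$ when the masses are carried by coalescing standard Brownian motions.

For $u\in[0,1]$, define a random configuration $\ka^{j,u}_s$ as follows. Put masses $uk_j$ and $(1-u)k_j$ on the paths $x_j+(B-M)/\sqrt2$ and $x_j+(B+M)/\sqrt2$. Here $B$ is a Brownian motion and $M$ is an independent Brownian meander of duration $s$. The other masses follow independent Brownian motions, which coalesce with each other and with these two paths. Set
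\begin{multline*}
(\mathcal A_sf)(\ka)=\frac2{\sqrt{\pi s}}\sum_j|k_j|\,\EE\Big[\int_0^1f(\ka_s^{j,u})\,du-\frac{f(\ka_s^{j,0})+f(\ka_s^{j,1})}2\Big]\\
-\frac12\sum_jk_j^2\,(\mathcal C_sf)(\ka),
\end{multline*}
and
\begin{equation}\label{e.U}
U_t=\sum_{r\ge0}\int_{s_i>0,\ s_1+\dots+s_r<t}\mathcal C_{t-s_1-\dots-s_r}\,\mathcal A_{s_1}\cdots\mathcal A_{s_r}\,ds .
\end{equation}
The series converges absolutely, because $\|\mathcal A_s\|\le cs^{-1/2}$.
\end{definition}

Write $\ka^\e\to\ka$ if the two configurations have the same masses and the positions converge. Write $f^\e\Rightarrow f$ if these functions are measurable and uniformly bounded, and $f^\e(\ka^\e)\to f(\ka)$ whenever $\ka^\e\to\ka$ and the atoms of $\ka$ avoid some fixed Lebesgue null set.

\begin{proposition}\label{p.conv}
If $f^\e\Rightarrow f$ and $N\e^2\to t>0$, then $(D^Nf^\e)(\ka^\e)\to(U_tf)(\ka)$ for all $\ka^\e\to\ka$.
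\end{proposition}

\begin{proof}
We claim that if $n\e^2\to s>0$, then
\[
(C^nf^\e)(\ka^\e)\to(\mathcal C_sf)(\ka),\qquad \e^{-2}(AC^nf^\e)(\ka^\e)\to(\mathcal A_sf)(\ka)
\]
for all $\ka^\e\to\ka$.

For the first limit, realize Donsker's theorem almost surely. Brownian paths cross immediately after meeting, and the walks cannot cross without meeting. So for small $\e$ the same atoms have merged in the discrete and continuous systems. The final positions have densities, hence avoid the null set.

For the second limit, $(S_j-C)C^nf^\e$ receives a contribution only if the walks from $x_j^\e\pm\e$ do not meet in $n$ steps. By the reflection principle this has probability $(2+o(1))/\sqrt{\pi n}$. We use Bolthausen's theorem \cite{Bol}: a centered walk of finite variance, conditioned to stay positive for $n$ steps, converges under diffusive scaling to the meander. So the difference of the two conditioned walks converges to $\sqrt2M$.

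Their sum moves, with independent fair signs, exactly at the steps when the difference does not. These steps have density $1/2$ even under the conditioning, since deviations are exponentially unlikely. Hence the sum converges to $2x_j+\sqrt2B$, with $B$ independent of $M$. The other atoms are added as in the first limit, and the claim follows.

Drop the terms of \eqref{e.dyson} containing $R$, and write the $r$th term as an integral over $s_i$ with $n_i=\lfloor s_i\e^{-2}\rfloor$. The integrand converges by $r+1$ applications of the claim. It is bounded by a constant times $c^r\prod_is_i^{-1/2}$, so dominated convergence gives \eqref{e.U}.
\end{proof}

\subsection{Convergence and exact formulas}

\begin{theorem}\label{t.main}
Let $p$ be admissible and let $\fh_0:\R\to\R$ be measurable. Suppose that the initial data, which depend on $\e$, satisfy $h_0(x^\e)\to\fh_0(x)$ for almost every $x$ and all $x^\e\to x$. Then
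\[
\e\, h(t_\e,x_\e)\longrightarrow\fh(t,x),\qquad \e^2t_\e\to t>0,\quad \e x_\e\to x,
\]
jointly in distribution at finitely many points $(t,x)$, with one choice of $t_\e$ for each $t$. The law of $\fh$ does not depend on $p$. Moreover:
\begin{enumerate}
\item $\fh$ is a Markov process with $\fh(0,\cdot)=\fh_0$. For $0\le s<t$,
\[
\EE\big[e^{i\br{\ka,\fh(t,\cdot)}}\,\big|\,\fh(r,\cdot),\ r\le s\big]=(U_{t-s}f_{\fh(s,\cdot)})(\ka).
\]
\item For $\lambda>0$, $\lambda^{-1}\fh(\lambda^2t,\lambda x)$ is the same process started from $\lambda^{-1}\fh_0(\lambda x)$.
\item Stationary initial data give the process $\fh$ started from a two-sided standard Cauchy process. In that case $\fh(t,\cdot)-\fh(t,0)$ is such a process for every $t$.
\end{enumerate}
\end{theorem}

We call $\fh$ the \emph{Cauchy fixed point}. The proof uses the following comparison, which is trivial for $p^\circ$ and is proved in general in Section \ref{s.univ}.

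\begin{proposition}\label{p.comp}
Let $p$ be admissible, $\ka^\e\to\ka$ and $N\e^2\to t>0$. Then, uniformly over all initial data,
\[
\EE\,e^{i\br{\ka^\e,h_N}}-(D^Nf_{h_0})(\ka^\e)\to0 .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t.main}]
Take times $0=t_0<t_1<\dots$, with $n_0=0$ and $n_a\e^2\to t_a$. Take configurations $\ka_a^\e\to\ka_a$, with $\ka_0=0$. Put
\[
F^\e_a(\ka)=\EE\exp\Big(i\sum_{b<a}\br{\ka^\e_b,h_{n_b}}+i\br{\ka,h_{n_a}}\Big).
\]
The Markov property and Proposition \ref{p.comp} give, along any $\ka^\e\to\ka$,
\[
F^\e_{a+1}=D^{n_{a+1}-n_a}\big[F^\e_a(\cdot+\ka_a^\e)\big]+o(1).
\]
By assumption, $F_0^\e\Rightarrow F_0=f_{\fh_0}$. Add the atoms of $\ka_a$ to the null set and use Proposition \ref{p.conv}. By induction, $F^\e_{a+1}$ converges along every $\ka^\e\to\ka$ to
\begin{equation}\label{e.rec}
F_{a+1}=U_{t_{a+1}-t_a}\big[F_a(\cdot+\ka_a)\big].
\end{equation}
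By \eqref{e.U}, the limiting one-point characteristic function is $\EE\,e^{ik\fh_0(x+B_t)}+O(|k|)$, which is continuous at $k=0$. This gives tightness, and hence convergence.

Next take $\ka=k\delta_x-k\delta_{x'}$, and use \eqref{e.short} on the first $\delta\e^{-2}$ steps of the dual. Under $C$ the two masses cancel in this time, except with probability $O(|x-x'|/\sqrt\delta)$. For small $\delta$ we get
\[
\big|1-\EE\,e^{ik(\fh(t,x)-\fh(t,x'))}\big|\le c\sqrt\delta+c|x-x'|/\sqrt\delta .
\]
So $\fh(t,\cdot)$ is continuous in probability and has a measurable version. Claim (1) now follows from \eqref{e.rec} and Fubini's theorem.

For (2), replace $\e$ by $\e/\lambda$. For (3), the characteristic function of $p$ is $1-|k|+o(k)$, so the stationary $h_0$ converges to the Cauchy process in the Skorokhod topology. Realize this convergence almost surely. The hypothesis then holds at every continuity point of the limit, and stationarity passes to the limit.
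\end{proof}

\begin{theorem}\label{t.limit}
Let $t>0$ and $\Sigma_{t,x}(\xi)=\exp(2ix/\xi-2t/\xi^2)$. If $\fh_0$ is the two-sided standard Cauchy process, then for $x_1>\dots>x_l$ and $k_j\ge0$,
\[
\EE\,e^{i\sum_jk_j\fh(t,x_j)}=\Det(\Sigma_{t,x_1},\dots,\Sigma_{t,x_l};\vec k).
\]
If $\fh_0=0$, then $\EE\,e^{ik\fh(t,x)}=\Det^{\rm odd}\big(e^{-4t/\xi^2};|k|\big)$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{t.fred} with masses $\e k_j$. Rescaling the interval replaces the masses by $k_j$ and the symbols by $\sigma^\e(\xi)=\sigma_{t_\e,x_\e}(\xi/\e)$. These satisfy $|\sigma^\e|\le1$ and converge to $\Sigma_{t,x}$ for $\xi\ne0$. Expanding the logarithm for $|\xi|\ge1$ gives
\[
\Big|1-\sigma^\e(\xi)+\frac{2i\e x_\e}{\xi-i}\Big|\le\frac c{1+\xi^2}.
\]
So the kernels converge boundedly, including on the diagonal, and the Fredholm series converge. The flat case is identical.
\end{proof}

\begin{rem}
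Deleting the splitting term from $\mathcal A_s$ gives the Brownian castle. The splitting is already visible in the flat one-point law. Only the terms $r\le2$ of \eqref{e.U} contribute below order $k^4$, and they give
\[
\EE\,e^{ik\fh(t,x)}=1-\frac t2k^2+\frac{4t^{3/2}}{9\sqrt\pi}|k|^3+O(k^4).
\]
The first-order term of $\Det^{\rm odd}$ gives the same coefficients, which provides an independent check. Thus the flat law has variance $t$ and an infinite third absolute moment.
\end{rem}

\section{Universality}\label{s.univ}

We need four lemmas. The first is proved in Appendix \ref{a.step}, and the next two in Appendix \ref{a.eq}.

\begin{lemma}\label{l.step}
For all $d$ and $|k|\le1$, we have $|\psi_d(k)-\psi^\circ_d(k)|\le ck^2$. As $k\to0$, the ratio $(\psi_d(k)-\psi_d^\circ(k))/k^2$ converges, locally uniformly in $d$, to a bounded continuous function $w(d)$ with $\int w\,(p*p)=0$.
\end{lemma}

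\begin{lemma}\label{l.tight}
For all initial data and all $t,R\ge1$, we have $\PP(|d(t,x)|>R)\le c(R^{-1/5}+t^{-1/2})$.
\end{lemma}

\begin{lemma}\label{l.eq}
Take any sequence of initial data, and any sequence of space-time rectangles whose side lengths both tend to infinity. The law of $(d(t,x+2j))_{j\in\Z}$, averaged over $(t,x)$ in the rectangle, converges weakly to $(p*p)^{\otimes\Z}$.
\end{lemma}

Let $\mathcal G_M$ be the set of configurations with at most $M$ atoms, all in $[-M,M]$.

\begin{lemma}\label{l.dualreg}
\emph{(i)} If $\ka^\e\to\ka$, then $\lim_{M\to\infty}\limsup_{\e\to0}\sup_{n\le T\e^{-2}}D^n(\ka^\e,\mathcal G_M^c)=0$.

\emph{(ii)} As $m\to\infty$, the total variation distance between $C^m(\ka',\cdot)$ and its translate by $2\e$ tends to zero, uniformly in $\e$ and $\ka'\in\mathcal G_M$.
\end{lemma}

\begin{proof}
(i) In \eqref{e.dyson}, a term with $r$ factors $A$ and no factor $R$ creates at most $r$ new atoms. This controls the number of atoms. In each step the right-most atom sends mass to the right with probability at most $\frac12+\e\bar k$. So its position is dominated by a walk which is tight after rescaling. The same holds on the left.

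(ii) At each step, all walks move in the same direction with conditional probability at least $2^{1-M}$. Condition on the set of such steps and on the moves at all other steps. The final configuration is then a fixed one, translated by a simple random walk. The length of this walk dominates a binomial variable with parameters $m$ and $2^{1-M}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.comp}]
Fix an arbitrary sequence of initial data. Let $\Phi_n(\ka)=\EE\,e^{i\br{\ka,h_n}}$ and $g_n=\e^{-2}(\Phi_{n+1}-D\Phi_n)$. Then
\begin{equation}\label{e.tel}
\Phi_N-D^N\Phi_0=\e^2\sum_{n<N}D^{N-1-n}g_n .
\end{equation}
Let $\bar h_n$ be the average of $h_n$ at the two neighboring sites. For $\ka=\sum_jk_j\delta_{\e x_j}$ and $d_j=d(n,x_j)$, Proposition \ref{p.dual} gives
\[
g_n(\ka)=\e^{-2}\,\EE\Big[e^{i\br{\ka,\bar h_n}}\Big(\prod_j\psi_{d_j}(\e k_j)-\prod_j\psi^\circ_{d_j}(\e k_j)\Big)\Big].
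\]
In particular $|g_n|\le c$, by Lemma \ref{l.step}.

Fix $\delta>0$ and put $m=\lfloor\delta\e^{-2}\rfloor$. In \eqref{e.tel}, discard the first and last $m$ values of $n$, at a cost $c\delta$. Replace $D^{N-1-n}$ by $D^{N-1-n-m}C^m$, at a cost $c\sqrt\delta$ by \eqref{e.short}. By Lemma \ref{l.dualreg}(i), it then suffices to prove, for fixed $\delta$ and $M$, that
\begin{equation}\label{e.goal}
\e^2\sum_{n=m}^N\ \sup_{\ka'\in\mathcal G_M}|(C^mg_n)(\ka')|\to0 .
\end{equation}

By Lemmas \ref{l.step} and \ref{l.tight}, uniformly over $n\ge m$ and over $\ka$ with at most $M$ atoms,
\[
g_n(\ka)=\sum_jk_j^2\,\EE\big[e^{i\br{\ka,\bar h_n}}w(d(n,x_j))\big]+o(1).
\]
Fix $\ell$. By Lemma \ref{l.dualreg}(ii), inside $C^mg_n$ we may average $g_n$ over translations by $0,2\e,\dots,2(\ell-1)\e$, with error $o(1)$. By Lemma \ref{l.tight}, these translations change $\br{\ka,\bar h_n}$ by $o(1)$ in probability. So $w(d(n,x_j))$ may be replaced by $W_\ell(n,x_j)$, where
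\[
W_\ell(n,x)=\frac1\ell\sum_{a=0}^{\ell-1}w(d(n,x+2a)).
\]

Under $C^m(\ka',\cdot)$, each atom is at the endpoint of one of at most $M$ simple random walks started in $[-M,M]$. The Gaussian bound for the random walk kernel therefore gives
\[
\sup_{\ka'\in\mathcal G_M}|(C^mg_n)(\ka')|\le c(\delta,M)\,\e\sum_xe^{-|\e x|}\,\EE|W_\ell(n,x)|+o(1).
\]
Apply Lemma \ref{l.eq} to each rectangle $m\le n\le N$, $j\le\e x<j+1$. Under the product measure, $\EE|W_\ell|\le c\ell^{-1/2}$, because $w$ is bounded and centered. Hence the upper limit of the left side of \eqref{e.goal} is at most $c(\delta,M)\ell^{-1/2}$. Letting $\ell\to\infty$ completes the proof.
\end{proof}

\appendix

\section{The one step estimate}\label{a.step}

\begin{proof}[Proof of Lemma \ref{l.step}]
Let $s(y)=\sin(ky/2)p(y)$, and define $s^\circ$ likewise. The density $L(y|d)$ is symmetric about $d/2$. The product formula for sines then gives
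\begin{equation}\label{e.ss}
\psi_d(k)-\cos(kd/2)=\frac{2(s*s)(d)}{(p*p)(d)} .
\end{equation}

We use an elementary bound. Let $a\in\{1,2\}$, and suppose that
\[
\int f=0,\qquad |f|\le c\br y^{-a-2},\qquad |g|\le c,\qquad |g'|\le c\br y^{-a-1}.
\]
Then $|(f*g)(d)|\le c\br d^{-a-1}$. To see this, write the convolution as $\int f(y)(g(d-y)-g(d))\,dy$ and split the integral at $|y|=|d|/2$.

Apply the bound with $(f,g,a)=(p-p^\circ,\,p^\circ,\,2)$ and with $(f,g,a)=((s-s^\circ)/k,\,s^\circ/k,\,1)$. In the second case $f$ is odd, and the constants do not depend on $k$. In both cases $f*f=O(\br d^{-a-2})$. We obtain
\[
p*p-p^\circ*p^\circ=O(\br d^{-3}),\qquad s*s-s^\circ*s^\circ=O(k^2\br d^{-2}).
\]
By \eqref{e.psi} and the inequality $|\sinc y-\cos y|\le c|y|$, we also have $\psi_d^\circ(k)-\cos(kd/2)=O(k^2\br d)$. Therefore
\[
\psi_d-\psi^\circ_d=\frac{2(s*s-s^\circ*s^\circ)}{p*p}+\big(\psi^\circ_d-\cos(kd/2)\big)\Big(\frac{p^\circ*p^\circ}{p*p}-1\Big)=O(k^2).
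\]

Now let $g(y)=yp(y)$. As $k\to0$, $s/k\to g/2$ in $L^2$, so $s*s/k^2\to g*g/4$ uniformly. Also $(\psi_d^\circ(k)-\cos(kd/2))/k^2\to-1/2$ locally uniformly. By \eqref{e.ss},
\[
w=\frac12\Big(\frac{g*g}{p*p}+1\Big).
\]
This function is continuous, and it is bounded by the first part. In particular $g*g$ is integrable.

The function $g-yp^\circ$ is odd and integrable. So the Fourier transform of $g$ is $i\sgn(j)e^{-|j|}+o(1)$ as $j\to0$. Its square tends to $-1$. Hence $\int g*g=-1$, which is the claim $\int w\,(p*p)=0$.
\end{proof}

\section{Local equilibrium}\label{a.eq}

If $|y|\le|d-y|$, then $|d-y|\ge|d|/2$, and so
\begin{equation}\label{e.Lb}
L(y|d)\le c\,p(y).
\end{equation}
By symmetry, $L$ is bounded.

\begin{proof}[Proof of Lemma \ref{l.tight}]
Call the \emph{parent} of a new height the nearer of its two neighbors, breaking ties by a fair coin. Let $\Delta$ be the distance to the parent. The symmetry $y\mapsto d-y$ shows that the directions of the parents are independent fair coins. Those at times after $s$ are independent of everything up to time $s$. By \eqref{e.Lb}, $\PP(\Delta>R\,|\,\text{past})\le c/R$. So the same tail bound holds for each $\Delta$ along an ancestral line.

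The ancestral lines of $(t,x\pm1)$ are coalescing simple random walks. They meet within $n\le t$ steps, except with probability $cn^{-1/2}$. When they do, $|d(t,x)|$ is at most a sum of $2n$ variables $\Delta$. Thus
\[
\PP(|d(t,x)|>R)\le cn^{-1/2}+cn^2/R .
\]
Take $n=\min(t,\lceil R^{2/5}\rceil)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.eq}]
The gaps evolve as follows. Each $d_j$ is split into $(y_j,y_j')$ according to $L$, and the new gaps are $d'_j=y_j'+y_{j+1}$. This chain is Feller.

By Lemma \ref{l.tight}, the averaged laws are tight. Any limit point $\mu$ is shift invariant and invariant for the chain, and it satisfies $\mu(|d_0|>R)\le cR^{-1/5}$. Given the old gaps and $y_1$, the vector $(d'_1,\dots,d'_n)$ is a volume preserving affine image of $(y_2,\dots,y_{n+1})$. Since $L$ is bounded, the $n$-site marginal of $\mu$ has density at most $c^n$. Together with the tail bound, this shows that its relative entropy $H_n$ with respect to $(p*p)^{\otimes n}$ is at most $cn$.

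Sample $d$ from $\mu$, and let $Y=(\dots,y_1,y_1',y_2,y_2',\dots)$. Consider the conditional law of the $n$ pairs $(y'_j,y_{j+1})$, $1\le j\le n$, given their sums. Let $J_n$ be its expected relative entropy with respect to independent splitting by $L$.

The relative entropy of $(y_1,y_1',\dots,y_{n+1},y_{n+1}')$ with respect to independent $p$ variables is $H_{n+1}$. Discard the two end coordinates and apply the chain rule. Since $d'$ has law $\mu$, this gives $H_{n+1}\ge H_n+J_n$, and so $\sum_{n<N}J_n\le cN$. On the other hand, relative entropy with respect to a product measure is superadditive and convex, so $J_{a+b}\ge J_a+J_b$. These two facts force $J_n=0$ for all $n$.

Therefore the law of $Y$ is unchanged when any one adjacent pair is resampled by $L$ given its sum. For the pairs $(y_j,y_j')$ this holds by construction. Resampled pairs are symmetric, so $Y$ is exchangeable. By de Finetti's theorem, $Y$ is conditionally i.i.d.\ with a random law $\pi$, which is the limit of its empirical measures. Resampling one pair does not change $\pi$, so almost surely $\pi\otimes\pi$ is invariant under resampling.

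It follows that $\pi$ has the positive, bounded, continuous density $f(y)=\int L(y|z)\,(\pi*\pi)(dz)$, and that
\[
\frac{f(y)f(y')}{p(y)p(y')}=\frac{(f*f)(y+y')}{(p*p)(y+y')} .
\]
Hence $f(y)=ce^{\lambda y}p(y)$ for some $\lambda$. Since $p$ has polynomial tails on both sides, $\lambda=0$. Thus $\pi=p$ and $\mu=(p*p)^{\otimes\Z}$.
\end{proof}

\end{document}
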